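\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Rank}{rank}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
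\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title{Rank-Stability of Generic Polynomial Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the threshold for rank-stability of underdetermined systems of non-commutative polynomial equations. A generic system of $r$ equations of degree $D$ in at least $r+2$ variables is rank-stable, with a linear rate: every approximate solution is a corner of a slightly larger exact solution. A generic complex system in $r+1$ variables is not rank-stable, provided that $r(D-1)\ge3$. A similar dichotomy holds for groups: fundamental groups of closed orientable hyperbolic surfaces are rank-stable, and those of finite-volume hyperbolic $3$-manifolds are not.
\end{abstract}

\maketitle

\section{Introduction}

A system of equations is stable in the sense of Ulam \cite{Ulam} if whatever nearly solves it lies near something that solves it exactly. For matrix equations, the answer depends both on the class of matrices and on the metric. In the operator norm, the equation $xy=yx$ is stable for self-adjoint matrices, by Lin \cite{Lin}, and unstable for unitary matrices, by Voiculescu \cite{Voiculescu}. Arzhantseva and P\u{a}unescu \cite{AP15} proved that it is stable for permutations with the Hamming metric. Stability in permutations has since been characterized for amenable groups by Becker, Lubotzky and Thom \cite{BLT}. Beyond the amenable case, Lazarovich, Levit and Minsky \cite{LLM} proved that surface groups are flexibly stable, and Ioana \cite{Ioana} proved that the product of a non-abelian free group with $\Z$ is not.

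The linear counterpart of the Hamming metric is the normalized rank, which underlies linear soficity \cite{AP17}. Elek and Grabowski \cite{EG} showed that unitary or self-adjoint matrices that almost commute in this metric are close to commuting matrices. Bauer, Blachar and Greenfeld \cite{BBG} began the study of arbitrary polynomial equations. They proved that finite-dimensional algebras are rank-stable, that stability passes to free products, direct products and matrix rings, and that many enveloping algebras are unstable. More recently, Bachner \cite{Bachner} obtained a weak form of stability for a class of amenable domains. Yan, Shen and Yang \cite{YSY} showed that every non-constant complex polynomial has approximate solutions of any accuracy.

The stability and instability results that we know of concern algebras with a special structure, and they do not say what happens for a typical equation. This paper answers that question for systems with more variables than equations, apart from three small cases.

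\subsection{Rank-stability}
For $A\in\Mat_n(F)$ put $\rk A=\frac1n\Rank A$, and let $\widehat A$ be the infinite matrix obtained by padding $A$ with zeros.

\begin{definition}[\cite{BBG}]
A system $P=(P_1,\dots,P_r)$ of polynomials in $F\langle x_1,\dots,x_d\rangle$ is \textbf{rank-stable} if for each $\eps>0$ there is $\delta>0$ with the following property. Whenever $A\in\Mat_n(F)^d$ satisfies $\rk P_j(A)<\delta$ for all $j$, there are $n'$ and $B\in\Mat_{n'}(F)^d$ with $P(B)=0$ and $\Rank(\widehat{A_i}-\widehat{B_i})<\eps n$ for all $i$.
\end{definition}

This depends only on the algebra $F\langle x_1,\dots,x_d\rangle/\langle P\rangle$ \cite[Theorem~4.1]{BBG}. For groups one uses invertible matrices, and a group is rank-stable over $F$ exactly when its group algebra is \cite[Theorem~6.3]{BBG}.

We call $A\in\Mat_n(F)^d$ a \textbf{corner} of $B\in\Mat_{n'}(F)^d$ if each $A_i$ is the upper left block of $B_i$. In that case $\Rank(\widehat{A_i}-\widehat{B_i})\le2(n'-n)$.

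\subsection{Results and structure of the paper}
A property holds for a \textbf{generic} system if it holds on a non-empty Zariski open subset of the space of coefficients.

\begin{theorem}\label{thm:main}
Consider systems of $r\ge1$ equations of degree $D\ge2$ in $d$ variables over an algebraically closed field $F$.
\begin{enumerate}
\item If $d\ge r+2$, then a generic system is rank-stable, with $\delta=\eps/(8r^3D^{r+1})$.
\item If $d=r+1$, $r(D-1)\ge3$ and $F=\C$, then a generic system is not rank-stable.
\end{enumerate}
\end{theorem}

For instance, a single generic complex equation of degree at least $4$ is rank-stable if and only if $d\ne2$; the case $d=1$ is covered by \cite[Theorem~5.1]{BBG}. Genericity cannot be dropped in (1), since $x_1x_2-x_2x_1=1$ is unstable over $\C$ however many variables are added. We do not treat the range $d\le r$, nor the cases $(r,D)=(1,2),(1,3),(2,2)$ with $d=r+1$.

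In Section~\ref{sec:basic} we introduce an explicit nondegeneracy condition on the leading terms of a system, and verify it for diagonal systems and for generic ones. In Section~\ref{sec:lemmas} we use a curve of scalar solutions to build an auxiliary solution of bounded size. In Section~\ref{sec:stability} we attach it to an arbitrary tuple of matrices so as to cancel an error of rank one. This gives the stability of nondegenerate systems (Theorem~\ref{thm:dilation}), and with it Theorem~\ref{thm:main}(1).

Section~\ref{sec:surface} proves that surface groups of genus at least two are rank-stable over every infinite field, again with a linear rate (Theorem~\ref{thm:surface}). This is the rank analogue of \cite{LLM}, by a different method. Finally, Section~\ref{sec:instability} proves Theorem~\ref{thm:main}(2), and shows that hyperbolic $3$-manifold groups are not rank-stable (Theorem~\ref{thm:3mfd}).

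\smallskip
\noindent\textit{Notation and terminology.}
Throughout, $P=(P_1,\dots,P_r)$ consists of polynomials of degree at most $D$, where $D\ge2$, and $f=(f_1,\dots,f_r)$ is its homogeneous part of degree $D$. As in \cite{ATV}, we regard $f$ as a multilinear map $(F^d)^D\to F^r$, whose $k$-th argument is substituted for the $k$-th letter of each monomial. The arguments may also be $d$-tuples of composable linear maps. We write $\xi^{[j]}$ for $j$ consecutive arguments equal to $\xi$, and $g^{\mathrm{ab}}$ for the commutative image of a polynomial $g$. In Sections~\ref{sec:basic}--\ref{sec:stability} the field $F$ is algebraically closed, of any characteristic.

\section{Nondegenerate Systems and Examples}\label{sec:basic}

For $\alpha,\beta\in F^d$ define a linear map $\Phi(\alpha,\beta)\colon F^d\to F^r$ by
\[
\Phi(\alpha,\beta)\eta=\sum_{j=0}^{D-1}f(\alpha^{[j]},\eta,\beta^{[D-1-j]}).
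\]
Thus $\Phi(0,\xi)\eta=f(\eta,\xi^{[D-1]})$ and $\Phi(\xi,0)\eta=f(\xi^{[D-1]},\eta)$, while $\Phi(\xi,\xi)$ is the Jacobian of $f^{\mathrm{ab}}$ at $\xi$.

\begin{definition}\label{def:nondeg}
Let $V\le F^d$ be a subspace. Restrict all the maps $\Phi(\alpha,\beta)$ to $V$, and put $Z=\{\xi\in V\mid f^{\mathrm{ab}}(\xi)=0\}$. A \textbf{crossing vector} at a non-zero $\xi\in Z$ is a vector
\[
f(\eta,\xi^{[D-2]},\eta')\in F^r,\qquad \eta\in\ker\Phi(0,\xi),\quad\eta'\in\ker\Phi(\xi,0).
\]
The system $P$ is \textbf{nondegenerate} if for some $V$ of dimension $r+2$:
\begin{enumerate}
\item[(N1)] $\Phi(\xi,\xi)$, $\Phi(\xi,0)$ and $\Phi(0,\xi)$ are onto for every non-zero $\xi\in Z$;
\item[(N2)] the crossing vectors span $F^r$.
\end{enumerate}
\end{definition}

No condition is placed on the terms of degree less than $D$.

\begin{example}[Diagonal systems]\label{ex:diag}
Let $d\ge r+2$ and $f=\sum_ic_ix_i^D$, where $c_i\in F^r$ and any $r$ of $c_1,\dots,c_{r+2}$ are independent. Let $V$ be spanned by the first $r+2$ coordinate vectors. A non-zero $\xi\in Z$ has at least $r+1$ non-zero coordinates. Hence
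\[
\Phi(\xi,0)=\Phi(0,\xi)\colon\ \eta\mapsto\sum_ic_i\xi_i^{D-1}\eta_i
\]
is onto. So is $\Phi(\xi,\xi)=D\Phi(\xi,0)$, if $D\neq0$ in $F$.

The linear relations among $c_1,\dots,c_{r+2}$ have a basis $(q_i)$, $(q_i\tau_i)$ with all $q_i\ne0$ and the $\tau_i$ distinct. For $s\notin\{\tau_i\}$, choose $\xi\in V$ with $\xi_i^D=q_i(s-\tau_i)$, and put $\eta_i=\eta_i'=\xi_i/(s-\tau_i)$. This gives the crossing vector $\sum_ic_iq_i/(s-\tau_i)$. The functions $1/(s-\tau_i)$ are independent, so (N2) holds in every characteristic. In particular, every complex equation
\[
x^D+y^D+z^D=(\text{terms of lower degree})
\]
is nondegenerate.
\end{example}

\begin{proposition}\label{prop:generic}
If $d\ge r+2$, then a generic system is nondegenerate. If $d=r+1$, then a generic system satisfies \textup{(N1)} with $V=F^d$.
\end{proposition}

\begin{proof}
We may assume that $V=F^d$ and $d\in\{r+1,r+2\}$. Fix $\xi\ne0$ and make it the first basis vector. The condition $\xi\in Z$ imposes $r$ linear conditions on $f$, and makes the first column of each matrix in (N1) vanish. For each of the three matrices, the remaining $r\times(d-1)$ block is a surjective linear function of the other coefficients of $f$. So the $f$ for which (N1) fails at $\xi$ have codimension $r+(d-r)=d$. Since $\dim\PP(V)=d-1$, condition (N1) is generic.

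Now let $d=r+2$. Take $f$ as in Example~\ref{ex:diag}, and points $\xi_1,\dots,\xi_r$ carrying crossing vectors that form a basis of $F^r$. This gives a point of the variety
\[
\{(f,\xi_1,\dots,\xi_r)\mid f^{\mathrm{ab}}(\xi_k)=0\text{ for all }k\}.
\]
The variety is cut out by $r^2$ equations, and its fiber $Z^r$ over our $f$ has codimension $r^2$ in $V^r$. Therefore a component through our point dominates the space of all $f$. Near that point the maps $\Phi(\xi_k,0)$ and $\Phi(0,\xi_k)$ remain onto, so their kernels form vector bundles, and the crossing vectors continue to span. Hence (N2) is generic.
\end{proof}

\section{Dilation Lemmas}\label{sec:lemmas}

In this section we construct the auxiliary solution. Fix a nondegenerate system $P$, with $V$ and $Z$ as in Definition~\ref{def:nondeg}, and put
\[
e=r(D-1),\qquad m=2e,\qquad m'=m+D-2,\qquad N=4rD^{r+1}.
\]
By (N1), the forms $f_i^{\mathrm{ab}}$ define a smooth complete intersection curve $C\subseteq\PP(V)$ of degree $D^r$. We use three standard facts \cite[Exercises II.8.4 and III.5.5]{Hartshorne}. The curve $C$ is irreducible. The space $H_j=H^0(C,\OO(j))$ consists of the forms of degree $j$ on $V$ modulo the ideal of the $f_i^{\mathrm{ab}}$. The canonical bundle is $\OO(e-2)$, so $H^1(C,\OO(j))=0$ for $j\ge e-1$.

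For a linear form $\ell$ on $V$, we identify $Z_\ell=\{\alpha\in Z\mid\ell(\alpha)=1\}$ with an open subset of $C$. We call $\beta\in V$ \textbf{good} if the maps
\begin{equation}\label{eq:good}
\Phi(\alpha,\ell(\alpha)\beta)\quad\text{and}\quad\Phi(\ell(\alpha)\beta,\alpha)
\end{equation}
are onto for every non-zero $\alpha\in Z$. By (N1), the vector $0$ is good. Being good is an open condition, since $C$ is projective.

\begin{lemma}\label{lem:good}
For all but finitely many points $[\xi]\in C$ there is a linear form $\ell$ such that $\ell(\xi)=0$ and $Z_\ell$ contains infinitely many good points.
\end{lemma}

\begin{proof}
Fix a non-zero $\beta\in Z$. Consider the points $[\alpha:s]\in\PP(V\oplus F)$ such that $\alpha\in Z$ and one of $\Phi(\alpha,s\beta)$, $\Phi(s\beta,\alpha)$ is not onto. They form a closed set, which misses the hyperplane $s=0$ by (N1). So it is a finite set $\{[\alpha_k:1]\}$. By (N1) again, $\alpha_k\ne\beta$.

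If $\xi$ is proportional neither to $\beta$ nor to any $\alpha_k-\beta$, we can choose $\ell$ with $\ell(\xi)=0$, $\ell(\beta)=1$ and $\ell(\alpha_k)\ne1$ for all $k$. Then $\beta\in Z_\ell$ is good, and so is a neighborhood of it.
\end{proof}

Fix such $\xi$ and $\ell$, and distinct good points $\beta_1,\dots,\beta_N\in Z_\ell$. Since $N>(m'+e)D^r$, evaluation at these points embeds $H_j$ in $F^N$ for $j\le m'+e$. We identify $H_j$ with its image.

\begin{lemma}\label{lem:bundle}
Let $\beta$ be good.
\begin{enumerate}
\item The map $V\otimes H_{m-1}\to H_{m'}^r$ given by $h\mapsto(\Phi(\beta_i,\beta)h(\beta_i))_i$ is onto.
\item If $h_1,\dots,h_N\in F^r$ are row vectors and $(h_i\Phi(\beta,\beta_i))_i\in V^*\otimes H_{m'}$, then $(h_i)_i\in H_{m-1}^r$.
\item For every $\eta'\in\ker\Phi(\xi,0)$ there is a $V$-valued form $g$ of degree $m$ such that $g(\xi)=\eta'$ and $\Phi(\alpha,0)g(\alpha)=0$ for all $\alpha\in Z$.
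\end{enumerate}
\end{lemma}

\begin{proof}
Either map in \eqref{eq:good} gives an exact sequence of vector bundles on $C$,
\[
0\to\KK\to V\otimes\OO\to\OO(D-1)^r\to0.
\]
The bundle $\KK$ has rank two and determinant $\OO(-e)$. Hence $\KK\cong\KK^*(-e)$ is a quotient of $\OO(-e)^{r+2}$. It follows that $H^1(C,\KK(m-1))=0$, which gives (1). It also follows that $\KK(m)$ is globally generated, which for $\beta=0$ gives (3).

For (2) we use the dual sequence
\[
0\to\OO(m-1)^r\to V^*\otimes\OO(m')\to\KK^*(m')\to0.
\]
Let $p$ be the section of the middle term with values $h_i\Phi(\beta,\beta_i)$. Its image in $\KK^*(m')\cong\KK(m'+e)\subseteq V\otimes\OO(m'+e)$ vanishes at all the $\beta_i$, so it is zero. Thus $p$ comes from some $h\in H_{m-1}^r$. Finally $h(\beta_i)=h_i$, because $\Phi(\beta,\beta_i)$ has rank $r$.
\end{proof}

To take the lower terms of $P$ into account, we work over $\Lambda=F[[t]]$ with the system $P^t(x)=t^DP(x/t)$, which reduces to $f$ modulo $t$. Since $V\le F^d$, an element of $V\otimes\End(S)$ is a $d$-tuple of operators on $S$.

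\begin{lemma}\label{lem:module}
Let $c$ be a crossing vector at $\xi$, and let $S=\Lambda^N$. There are submodules $S_0\subseteq S_1\subseteq\cdots$ of $S$, and tuples $T\in V\otimes\End(S)$, $\mathbf x\in V\otimes S^*$ and $\mathbf y\in V\otimes S_m$, such that:
\begin{enumerate}
\item $P^t(T)=0$, $T\equiv\diag(\beta_1,\dots,\beta_N)\pmod t$, and $T_iS_j\subseteq S_{j+1}$ for all $i,j$;
\item for $j\le m'$, the module $S_j$ is a direct summand of $S$ with reduction $H_j$;
\item $\mathbf x$ vanishes on $S_{m'-1}$, and $f(\mathbf x,T^{[D-1]})$ vanishes on $S_{m-1}$;
\item $f(T^{[D]})S_{m-1}\subseteq S_{m'}^r$ and $f(T^{[D-1]},\mathbf y)\in S_{m'}^r$;
\item $f(\mathbf x,T^{[D-2]},\mathbf y)=c$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $(\Phi(\beta_i,\beta_i),\ell)\colon V\to F^{r+1}$ is onto, because its first component is onto and kills $\beta_i$. By Hensel's lemma, $\beta_i$ lifts to $b_i\in V\otimes\Lambda$ with $P^t(b_i)=0$ and $\ell(b_i)=1$. Put $T=\diag(b_1,\dots,b_N)$. Let $S_j$ consist of the vectors $(h(b_i))_i$, where $h$ is a commutative polynomial on $V$, over $\Lambda$, of degree at most $j$. Then (1) holds.

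Let $Q_j$ be the module of such polynomials, modulo the span of the multiples of $\ell-1$ and of the $(P_i^t)^{\mathrm{ab}}$ that have degree at most $j$. Homogenizing by $\ell$ shows that $Q_j/tQ_j=H_j$. So for $j\le m'$ the evaluation map $Q_j\to S$ is injective modulo $t$. By Nakayama's lemma it is split injective. This proves (2) and identifies $Q_j$ with $S_j$.

Write $c=f(\eta,\xi^{[D-2]},\eta')$ as in Definition~\ref{def:nondeg}. Taking the homogeneous part of degree $m'$ and evaluating it at $\xi$ defines a functional on $Q_{m'}$, since $f^{\mathrm{ab}}(\xi)=0$ and $\ell(\xi)=0$. Extend it to $\lambda\in S^*$. Put $\mathbf x=\eta\otimes\lambda$ and $\mathbf y=(g(b_i))_i$, with $g$ from Lemma~\ref{lem:bundle}(3). Then (3) follows from $\Phi(0,\xi)\eta=0$, and (5) follows from $g(\xi)=\eta'$.

At the points $b_i$, the system $f^{\mathrm{ab}}$ agrees with $(f-P^t)^{\mathrm{ab}}$, which has degree at most $D-1$. This gives the first part of (4). It gives the second part too, because each coordinate of $\Phi(\alpha,0)g(\alpha)$ is a combination of the $f_i^{\mathrm{ab}}$ with coefficients of degree $m-1$.
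\end{proof}

\section{Stability of Nondegenerate Systems}\label{sec:stability}

Together with Proposition~\ref{prop:generic}, the next theorem proves Theorem~\ref{thm:main}(1).

\begin{theorem}\label{thm:dilation}
Let $P$ be nondegenerate. Let $A\in\Mat_n(F)^d$ and $\rho=\sum_j\Rank P_j(A)$. Then $A$ is a corner of an exact solution of size at most $n+4r^2D^{r+1}\rho$. In particular, $P$ is rank-stable, with $\delta=\eps/(8r^3D^{r+1})$.
\end{theorem}

We change $P(A)$ by one matrix of rank one at a time. The tuple $\mathbf y$ leads from $F^n$ into $S$, and $\mathbf x$ leads back. The round trip takes at least $D$ letters, so it contributes a single term to the upper left block. The errors created in the other blocks are then removed by Hensel's lemma, using only perturbations that do not affect the round trip.

\begin{proposition}\label{prop:rankone}
Let $c$ be as in Lemma~\ref{lem:module}. Let $A\in\Mat_n(F)^d$, and let $u$ be a column and $v$ a row of length $n$. Then $A$ is a corner of some $B\in\Mat_{n+N}(F)^d$ with
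\begin{equation}\label{eq:goal}
P(B)=(P(A)+c\otimes uv)\oplus0_N.
\end{equation}
\end{proposition}

\begin{proof}
Let $M=\Lambda^n$. We define two submodules of $\End(M\oplus S)$:
\begin{align*}
\mathcal E&=\{U_1+U_2\mid\Image U_1\subseteq S_{m-1},\ U_2(M\oplus S_{m'})=0\},\\
\mathcal R&=\{G\mid G(M\oplus S_{m-1})\subseteq S_{m'}\}.
\end{align*}
In a basis adapted to $S_{m-1}\subseteq S_{m'}\subseteq S$, both are spanned by matrix units. So they are direct summands, and their reductions modulo $t$ have the same descriptions with $H_j$ in place of $S_j$.

Put $x=t\,u\mathbf x$ and $y=t^{D-1}\mathbf yv$. For $U\in V\otimes\mathcal E$, let
\[
X(U)=\begin{pmatrix}tA&x\\y&T\end{pmatrix}+U,\qquad
\Psi(U)=P^t(X(U))-\big(t^D(P(A)+c\otimes uv)\oplus0\big).
\]
The upper left block of $X(U)$ is $tA$ for every $U$.

\smallskip
STEP I: $\Psi(U)\in\mathcal R^r$ for every $U$. Write $X=X(U)$, and take $w\in M$ and $s\in S_{m-1}$. For $1\le k\le D-1$ we have
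\[
X_{i_k}\cdots X_{i_1}(w,s)=(t^kA_{i_k}\cdots A_{i_1}w,\ s_k),
\]
where $s_k\in S_{m-1+k}$ and
\begin{equation}\label{eq:sk}
s_k\equiv T_{i_k}\cdots T_{i_2}(T_{i_1}s+y_{i_1}w)\pmod{S_{m-2+k}}.
\end{equation}
This follows by induction on $k$. Indeed, each of these letters is applied to an element of $M\oplus S_{m'-1}$, where $x$ and $U_2$ contribute nothing, while $U_1$ and $y$ take values in $S_{m-1}$ and $S_m$, respectively.

A $D$-th letter is applied to an element of $M\oplus S_{m'}$, on which $U_2$ still vanishes. So \eqref{eq:sk} also holds for $k=D$, and the first component acquires the additional term
\[
x_{i_D}T_{i_{D-1}}\cdots T_{i_2}(T_{i_1}s+y_{i_1}w).
\]
Summing over all monomials, we find that modulo $S_{m'}^r$,
\[
P^t(X)\begin{pmatrix}w\\s\end{pmatrix}\equiv
\begin{pmatrix}t^DP(A)w+f(x,T^{[D-2]},y)w+f(x,T^{[D-1]})s\\ f(T^{[D-1]},y)w+f(T^{[D]})s\end{pmatrix}.
\]
By Lemma~\ref{lem:module}(3)--(5), the first component is $t^D(P(A)+c\otimes uv)w$ and the second lies in $S_{m'}^r$. This proves Step~I.

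\smallskip
STEP II: The polynomial map $\Psi\colon V\otimes\mathcal E\to\mathcal R^r$ has a zero. Modulo $t$, the tuple $X(0)$ is diagonal. Its diagonal entries $\gamma_1,\dots,\gamma_{n+N}$ are $0,\dots,0,\beta_1,\dots,\beta_N$, which are good and lie in $Z$. Thus $\Psi(0)\equiv0\pmod t$. Modulo $t$, the derivative of $\Psi$ at $0$ applies $\Phi(\gamma_p,\gamma_q)$ to the $(p,q)$ entry of $U$, which is an element of $V$. We show that this derivative is onto.

Apply Lemma~\ref{lem:bundle}(1) to each column of $U_1$. It shows that the image of the derivative contains all $r$-tuples of operators with values in $H_{m'}$.

Each row of $U_2$ is an arbitrary element $(\mu_i)_i$ of $V\otimes H_{m'}^\perp$, and the $p$-th row is sent to $(\Phi(\gamma_p,\beta_i)\mu_i)_i$. By Lemma~\ref{lem:bundle}(2), the annihilator of all such rows is contained in $H_{m-1}^r$. So the image also contains all $r$-tuples of operators vanishing on $F^n\oplus H_{m-1}$.

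These two families span $(\mathcal R/t\mathcal R)^r$. Hensel's lemma now gives $U$ with $\Psi(U)=0$.

\smallskip
For this $U$, the tuple $B=t^{-1}X(U)$ has corner $A$ and satisfies \eqref{eq:goal}, but its entries lie in $F((t))$. Both requirements are polynomial equations over $F$ in the entries of $B$. By the Nullstellensatz they have a solution in $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dilation}]
The kernels of $\Phi(\xi,0)$ and $\Phi(0,\xi)$ form vector bundles on $C$. Hence a linear form that kills the crossing vectors at all but finitely many points kills all crossing vectors. By (N2), there is therefore a basis $c_1,\dots,c_r$ of $F^r$ consisting of crossing vectors at points allowed by Lemma~\ref{lem:good}.

Write $-P(A)=\sum_kc_k\otimes R_k$. Each $R_k$ is a linear combination of the $P_j(A)$, so it is a sum of at most $\rho$ matrices of rank one. Apply Proposition~\ref{prop:rankone} to these terms in turn, padding the remaining ones with zeros. After at most $r\rho$ steps we reach an exact solution of size at most $n+r\rho N$.
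\end{proof}

\section{Surface Groups}\label{sec:surface}

For surface groups the enlargement can be written down explicitly. We use the convention $[a,b]=aba^{-1}b^{-1}$.

\begin{theorem}\label{thm:surface}
Let $F$ be an infinite field and $g\ge2$. Let $A_1,B_1,\dots,A_g,B_g\in\GL_n(F)$, and put $\rho=\Rank(\prod_i[A_i,B_i]-\Id_n)$. Then this tuple is a corner of a tuple in $\GL_{n+2\rho}(F)$ satisfying $\prod_i[\widetilde A_i,\widetilde B_i]=\Id$. In particular, the fundamental group of the closed orientable surface of genus $g$ is rank-stable over $F$, with $\delta=\eps/4$.
\end{theorem}

\begin{proof}
Assume $\rho>0$. For $i\ge3$ we pad $A_i$ and $B_i$ with $\Id_{2\rho}$. Put
\[
W=\Big(\prod_{i\ge3}[A_i,B_i]\Big)^{-1},\qquad\widetilde W=W\oplus\Id_{2\rho},\qquad G=W[A_2,B_2]^{-1}.
\]
We must arrange that $[\widetilde A_1,\widetilde B_1][\widetilde A_2,\widetilde B_2]=\widetilde W$.

The first commutator will correct the upper left block. Write $[A_1,B_1]-G=uvB_1^{-1}$, where $u$ is $n\times\rho$ and $v$ is $\rho\times n$. Let $\sigma$ exchange the summands of $F^\rho\oplus F^\rho$, and put $x=(0\ \ u)$ and $y=\binom v0$. Then $xy=0$ and $x\sigma y=uv$. Set
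\[
\widetilde A_1=\begin{pmatrix}A_1&x\\0&\sigma\end{pmatrix},\qquad
\widetilde B_1=\begin{pmatrix}B_1&0\\y&\sigma\end{pmatrix}.
\]
The first block row of $\widetilde A_1\widetilde B_1$ is $(A_1B_1\ \ x\sigma)$. The first block column of $\widetilde A_1^{-1}\widetilde B_1^{-1}$ has entries $A_1^{-1}B_1^{-1}$ and $-yB_1^{-1}$. So the upper left block of $[\widetilde A_1,\widetilde B_1]$ is $G$. Since $\det G=1$, block elimination gives
\[
[\widetilde A_1,\widetilde B_1]=u_-(G\oplus Q)u_+,\qquad\det Q=1.
\]
Here and below, the subscripts $+$ and $-$ indicate upper and lower block triangular matrices with identity diagonal blocks.

The second commutator will remove $Q$ and $u_\pm$. Over an infinite field, every matrix of determinant one is a commutator of invertible matrices \cite{Thompson}. Write $Q^{-1}=[\alpha,\beta]$, and rescale $\alpha$ so that its characteristic polynomial is coprime to that of $A_2$. Put $A=A_2\oplus\alpha$, $B=B_2\oplus\beta$ and $A'=BA^{-1}B^{-1}$. Then $(G\oplus Q)AA'=\widetilde W$.

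The two diagonal blocks of $A$ have no common eigenvalue, and the same holds for $A'$. Solving two Sylvester equations, we find $e_\pm$ with
\[
e_+Ae_+^{-1}=u_+^{-1}A,\qquad e_-A'e_-^{-1}=A'\,\widetilde W^{-1}u_-^{-1}\widetilde W.
\]
The matrices $\widetilde A_2=e_+Ae_+^{-1}$ and $\widetilde B_2=e_-Be_+^{-1}$ have upper left blocks $A_2$ and $B_2$. Their commutator is $(e_+Ae_+^{-1})(e_-A'e_-^{-1})$. Therefore
\[
[\widetilde A_1,\widetilde B_1][\widetilde A_2,\widetilde B_2]=u_-(G\oplus Q)AA'\,\widetilde W^{-1}u_-^{-1}\widetilde W=\widetilde W.\qedhere
\]
\end{proof}

\section{Instability}\label{sec:instability}

From now on $F=\C$. We construct approximate solutions that are too rigid to admit certain endomorphisms of small rank, and then show that nearby exact solutions would provide such endomorphisms. Playing expansion against an almost commuting operator is an idea of Ioana \cite{Ioana}, in the setting of permutations. The use of ideals that are finitely generated on one side comes from \cite[Theorem~8.2]{BBG}.

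\subsection{Limit objects}
Fix a non-principal ultrafilter $\mathcal U$ on the positive integers, and positive integers $n_k$, to be chosen in Lemma~\ref{lem:rigid}. An \textbf{object} is a sequence $M=(M_k)$ of vector spaces with $\dim M_k=O(n_k)$. Its dimension is $\dim M=\lim_{\mathcal U}\dim M_k/n_k$. A morphism is a sequence of linear maps, taken modulo the sequences $(a_k)$ with $\lim_{\mathcal U}\Rank(a_k)/n_k=0$.

This is the quotient of the abelian category of such sequences by the subcategory of sequences of dimension zero. Subobjects are represented by sequences of subspaces, and kernels and images are computed termwise. Dimension is additive, and vanishes only on the zero object. For a $\C$-algebra $\Alg$, an \textbf{$\Alg$-object} is an object $M$ with a homomorphism $\Alg\to\End M$. We call $z\in\End M$ \textbf{diffuse} if $z-\lambda$ is invertible for every sequence of scalars $\lambda=(\lambda_k)$.

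\begin{lemma}\label{lem:objects}
\begin{enumerate}
\item If $\Alg$ is rank-stable, then every $\Alg$-object is isomorphic to one given by a sequence $(X_k)$ of $\Alg$-modules.
\item Suppose that the object given by $\Alg$-modules $X_k$ is annihilated by an ideal $I$ that is finitely generated as a left ideal. Then the $X_k$ can be chosen so that $IX_k=0$.
\item If $z=(z_k)\in\End M$ is diffuse and $0\le\tau\le\dim M$, then there are polynomials $p_k$ such that $(p_k(z_k))$ has image of dimension $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Represent the generators by matrices, and replace these approximate solutions by exact ones at rank distance $o(n_k)$ along $\mathcal U$. By \cite[Lemma~3.2]{BBG}, the sizes need only change by $o(n_k)$. Padding or truncating vectors then gives the isomorphism.

(2) The submodule $\{v\in X_k\mid Iv=0\}$ is the common kernel of finitely many left generators of $I$. So it has codimension $o(n_k)$ along $\mathcal U$.

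(3) The largest eigenspace of $z_k$ has dimension $o(n_k)$ along $\mathcal U$. Multiply together the linear factors of the characteristic polynomial of $z_k$, one at a time. The rank of the product falls from $\dim M_k$ to $0$, in steps bounded by that dimension.
\end{proof}

\subsection{Expanders with a diffuse endomorphism}
Lubotzky and Zelmanov \cite{LZ} obtained dimension expanders from property (T). We need a version of their argument for multiples of an irreducible representation. It uses slope stability, which was related to dimension expansion by Reineke \cite{Reineke}. Fix a finite generating set $\Sigma$ of $\SL_3(\Z)$. For a subspace $W$ of a representation, put
\[
\partial W=\sum_{g\in\Sigma}\big(\dim(W+gW)-\dim W\big).
\]

\begin{lemma}\label{lem:expander}
There is $\kappa>0$ with the following property. Let $\HH$ be a finite-dimensional irreducible unitary representation of $\SL_3(\Z)$, and let $W\le\C^k\otimes\HH$. Then there is $Y\le\C^k$ such that
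\[
\dim(W+Y\otimes\HH)-\dim(W\cap(Y\otimes\HH))\le2\kappa\,\partial W.
\]
\end{lemma}

\begin{proof}
Let $h=\dim\HH$, and let $\Pi$ be the orthogonal projection onto $W$. In the Hilbert--Schmidt norm,
\[
\|g\Pi g^{-1}-\Pi\|^2\le2(\dim W-\dim(W\cap gW)).
\]
By Schur's lemma, the invariant operator nearest to $\Pi$ is $\pi\otimes\Id$, where $\pi$ is the normalized partial trace of $\Pi$. Property (T) \cite{BHV} therefore gives an absolute constant $\kappa$ with
\begin{equation}\label{eq:gap}
\|\Pi-\pi\otimes\Id\|^2\le\kappa\,\partial W.
\end{equation}

Call $\mu=\dim W/(kh)$ the slope of $W$. Call $W$ semistable if $\dim(W\cap(Y\otimes\HH))\le\mu h\dim Y$ for all $Y\le\C^k$. This is semistability for the action of $\SL_k(\C)$ on the Grassmannian \cite[Proposition~1.14]{Simpson}. By the Kempf--Ness theorem \cite{KN}, the orbit closure of a semistable $W$ contains a zero of the moment map, that is, a subspace with $\pi=\mu\,\Id$. The function $\partial$ is constant on the orbit and can only decrease in a limit. So for semistable $W$, \eqref{eq:gap} gives
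\[
kh\,\mu(1-\mu)\le\kappa\,\partial W.
\]

For general $W$, take the Harder--Narasimhan filtration $0=Y_0<\dots<Y_q=\C^k$. The images $W_i$ of $W\cap(Y_i\otimes\HH)$ in $(Y_i/Y_{i-1})\otimes\HH$ are semistable, with decreasing slopes $\mu_i$. The $i$-th graded piece of $W+gW$ contains $W_i+gW_i$, so $\sum_i\partial W_i\le\partial W$. Let $Y$ be the last $Y_i$ with $\mu_i>\frac12$, or $0$ if there is none. The quantity to be bounded is
\[
\sum_ih\dim(Y_i/Y_{i-1})\min\{\mu_i,1-\mu_i\}\le2\kappa\sum_i\partial W_i\le2\kappa\,\partial W.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:rigid}
The $n_k$ can be chosen so that, for every finite field extension $L$ of $\C(z)$, there are a non-zero $L$-object $E$ and $L$-linear $a,b\in\End E$ such that:
\begin{enumerate}
\item the only $L$-subobjects of $E$ invariant under $a$ and $b$ are $0$ and $E$;
\item $z$ is diffuse on $E$;
\item $a$, $b$, $a-1$, $b-1$ and $a-b$ are invertible.
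\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y\le\C^k$ and $j=\min\{\dim Y,k-\dim Y\}$. Call a $k\times k$ Toeplitz matrix \emph{bad for $Y$} if the induced map $Y\to\C^k/Y$ has rank less than $j$. The bad matrices form a proper closed subset. Indeed, the Toeplitz matrix $(s^{p-q})_{p,q}$ is the product of the column $(s^p)_p$ and the row $(s^{-q})_q$. For generic $s_1,\dots,s_j$, the columns are independent modulo $Y$ and the rows are independent on $Y$. So the sum of the $j$ corresponding matrices is not bad.

Choose irreducible unitary representations $\HH_k$ of $\SL_3(\Z)$, of finite dimensions $h_k\ge2k^2$, and put $n_k=kh_k$. Choose a generic $h_k$-tuple of $k\times k$ Toeplitz matrices. The Grassmannians of $\C^k$ have dimension less than $k^2$, so for every $Y$ fewer than $k^2$ members of the tuple are bad. Using a basis of $\HH_k$, let $\tau_k\in\End(\C^k\otimes\HH_k)$ be the direct sum of the tuple. Then for every $Y$,
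\begin{equation}\label{eq:toeplitz}
\dim\big(Y\otimes\HH_k+\tau_k(Y\otimes\HH_k)\big)-\dim(Y\otimes\HH_k)\ge\tfrac12h_k\min\{\dim Y,k-\dim Y\}.
\end{equation}

Let $E_0=(\C^k\otimes\HH_k)$, and let $a_1,\dots,a_q\in\End E_0$ be the elements of $\Sigma$ together with $(\tau_k)$. By Lemma~\ref{lem:expander}, a subobject invariant under $\Sigma$ has the form $(Y_k\otimes\HH_k)$. By \eqref{eq:toeplitz}, only $0$ and $E_0$ are invariant under all the $a_i$.

Let $z$ act on $E_0$ by the nilpotent shift of $\C^k$. It is diffuse, so $E_0$ is a $\C(z)$-object. The commutator of the shift with a Toeplitz matrix has rank at most $2$, so all the $a_i$ are $\C(z)$-linear.

The object $L\otimes_{\C(z)}E_0$ is a finite direct sum of copies of $E_0$, so it has finite length under the $a_i$. Let $E_1$ be a minimal non-zero subobject invariant under $L$ and the $a_i$. Put $E=E_1^q$ and $a=\diag(1,\dots,q)$. Let $b$ be the tridiagonal matrix with diagonal $a_1,\dots,a_q$ and with identities next to the diagonal. An $L$-subobject invariant under $a$ has the form $\bigoplus_iW_i$. Invariance under $b$ forces all the $W_i$ to be equal and invariant under $a_1,\dots,a_q$. This proves (1), and (2) is inherited from $E_0$.

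An endomorphism has at most countably many eigenvalues in $\C$, since its eigenspaces are independent. So (3) holds after adding suitable scalars to $a$ and $b$.
\end{proof}

\subsection{Generic systems in $r+1$ variables}
Let $d=r+1$ and $r(D-1)\ge3$, and let $P$ be generic. Put $\Alg=\C\langle x_1,\dots,x_d\rangle/\langle P\rangle$. Let $J$ be the ideal generated by the commutators, and let $R=\Alg/J$. By Bertini's theorem, $R$ is a one-dimensional domain. Let $K$ be its field of fractions, and let $\beta\in K^d$ be the image of $(x_1,\dots,x_d)$. By Proposition~\ref{prop:generic}, (N1) holds with $V=\C^d$. In particular, the $f_i^{\mathrm{ab}}$ form a regular sequence.

\begin{lemma}\label{lem:fg}
The ideal $J$ is finitely generated as a left ideal and as a right ideal.
\end{lemma}

\begin{proof}
Let $\mathcal B=\C\langle x_1,\dots,x_d\rangle/\langle f\rangle$. Let $\mathcal B_+$ be its augmentation ideal, $\bar J$ its commutator ideal, and $\bar R=\mathcal B/\bar J$. Write $f_j=\sum_ix_if_{ji}$. There is an exact sequence of right modules
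\[
\mathcal B^r\xrightarrow{(f_{ji})}\mathcal B^d\xrightarrow{(x_i)}\mathcal B\to\C\to0.
\]
Hence $\bar J/\mathcal B_+\bar J=\Tor_1^{\mathcal B}(\C,\bar R)$ is the middle homology of $\bar R^r\to\bar R^d\to\bar R$. At a non-zero point $\xi\in Z$, the first map is the transpose of $\Phi(0,\xi)$, which is injective, and the second map is surjective. Since $d=r+1$, the complex is split exact near $\xi$. So its homology is supported at the origin, and is finite-dimensional. By the graded Nakayama lemma, $\bar J$ is finitely generated as a left ideal.

Filter $\Alg$ by degree. As the $f_i^{\mathrm{ab}}$ form a regular sequence, $\gr R=\bar R$. So the surjection $\mathcal B\to\gr\Alg$ carries $\bar J$ onto $\ker(\gr\Alg\to\gr R)=\gr J$. Thus $\gr J$, and hence $J$, is finitely generated on the left. The argument on the right is symmetric.
\end{proof}

Define linear maps $\Phi_P(\alpha,\gamma)$ by
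\[
P\begin{pmatrix}\alpha&\zeta\\0&\gamma\end{pmatrix}=\begin{pmatrix}P(\alpha)&\Phi_P(\alpha,\gamma)\zeta\\0&P(\gamma)\end{pmatrix}.
\]
Telescoping gives $\Phi_P(\alpha,\gamma)(\alpha-\gamma)=P(\alpha)-P(\gamma)$.

\begin{lemma}\label{lem:five}
There are a finite Galois extension $L/K$, distinct $\alpha_1,\dots,\alpha_5\in L^d$, and $\zeta_1,\dots,\zeta_5\in L^d$ such that each $\left(\begin{smallmatrix}\alpha_i&\zeta_i\\0&\beta\end{smallmatrix}\right)$ is a non-commuting solution of $P$.
\end{lemma}

\begin{proof}
For a scalar solution $\gamma$, call $\alpha\ne\gamma$ a \emph{neighbor} of $\gamma$ if $P(\alpha)=0$ and $\Rank\Phi_P(\alpha,\gamma)<r$. If $\alpha$ and $\gamma$ are solutions that differ in the $i$-th coordinate, then the $i$-th column of $\Phi_P(\alpha,\gamma)$ is a combination of the others. So neighbors are locally defined by $d$ equations, namely $P(\alpha)=0$ and the vanishing of one minor.

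Consider the special system $P_j=x_j^D-x_d^D$ and the point $\gamma=(1,\dots,1)$. Its neighbors are the vectors of $D$-th roots of unity with at least two coordinates different from $1$. There are $D^d-1-d(D-1)$ of them, and this number is at least $5$ when $r(D-1)\ge3$.

An isolated zero of $d$ holomorphic equations in $d$ unknowns persists under small perturbations. The pairs $(P,\gamma)$ with $P(\gamma)=0$ form an affine space. Those for which $\gamma$ has at least five neighbors therefore form a constructible subset with non-empty Euclidean interior, so they include a dense Zariski open set. Consequently, for generic $P$, the generic point $\beta$ has five distinct neighbors $\alpha_i$ over the algebraic closure of $K$.

Choose $\zeta_i\in\ker\Phi_P(\alpha_i,\beta)$ not proportional to $\alpha_i-\beta$. The upper right entries of the commutators are, up to sign, the $2\times2$ minors of the pair $\zeta_i,\alpha_i-\beta$. So the resulting solutions do not commute.
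\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $c_1,\dots,c_s$ generate $J$ on each side. Fix a non-constant $z\in R$. Take $L$ from Lemma~\ref{lem:five}, and $E,a,b$ from Lemma~\ref{lem:rigid}.

\smallskip
STEP I: The approximate solution. We use the classical encoding of two operators by five subspaces. In $M_0=E\oplus E$, let $U_1=E\oplus0$ and $U_2=0\oplus E$, and let $U_3,U_4,U_5$ be the graphs of $1,a,b$. Any two of these are complementary. Let $\pi_i\colon M_0\to M_i=M_0/U_i$ be the projections. For an $L$-subobject $W\le M_0$, we claim that
\begin{equation}\label{eq:stable}
\sum_{i=1}^5\dim\pi_i(W)\ge\tfrac52\dim W,\quad\text{with equality only if }W=0\text{ or }W=M_0.
\end{equation}
The inequality follows by summing $\dim(W\cap U_i)+\dim(W\cap U_j)\le\dim W$ over all pairs. If equality holds, then $W=(W\cap U_i)\oplus(W\cap U_j)$ for all $i\ne j$. Using $U_1,U_2,U_3$ we get $W=W_0\oplus W_0$. Using $U_4,U_5$ we see that $W_0$ is invariant under $a$ and $b$. This proves \eqref{eq:stable}.

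Put $M'=M_1\oplus\dots\oplus M_5$ and $M=M'\oplus M_0$. Let $(x_1,\dots,x_d)$ act on $M$ by
\[
\begin{pmatrix}\diag(\alpha_1,\dots,\alpha_5)&(\zeta_i\pi_i)_i\\0&\beta\end{pmatrix}.
\]
By Lemma~\ref{lem:five}, this makes $M$ an $\Alg$-object, and $J^2M=0$.

For $c\in J$, let $\lambda_i(c)\in L$ be the upper right entry of the value of $c$ on the $i$-th solution in Lemma~\ref{lem:five}. Then $\lambda_i\ne0$, and $\lambda_i(gcg')=g(\alpha_i)\lambda_i(c)g'(\beta)$ for $g,g'\in\Alg$. The $\alpha_i$ are distinct, so independence of characters shows that the $\lambda_i$ are independent over $L$. Since the $c_j$ generate $J$ on the right, the five vectors $(\lambda_i(c_j))_j\in L^s$ are independent as well. Hence the $L$-linear morphism
\[
\mu\colon M_0^s\to M',\qquad(v_j)\mapsto\sum_jc_jv_j=\Big(\pi_i\sum_j\lambda_i(c_j)v_j\Big)_i
\]
satisfies $\mu(W^s)=\bigoplus_i\pi_i(W)$ for every $L$-subobject $W\le M_0$. In particular, $\mu$ is onto and $JM=M'$.

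Call $\theta\in\End M_0$ \emph{admissible} if it is $K$-linear and its diagonal action on $M_0^s$ preserves $\ker\mu$.

\smallskip
STEP II: A non-zero admissible $\theta$ satisfies $\dim\Image\theta\ge\dim M_0/[L:K]$. The algebra $L\otimes_KL\cong\prod_{g\in\mathrm{Gal}(L/K)}L$ acts on the admissible endomorphisms by $(l\otimes l')\theta=l\theta l'$. Its idempotents decompose $\theta$ as $\sum_g\theta_g$, where $\theta_g$ is admissible and $g$-semilinear. Each $\theta_g$ is a sum of $[L:K]$ terms $l\theta l'$. It therefore suffices to show that a non-zero $\theta_g$ is invertible.

The kernel $W$ and the image $W'$ of $\theta_g$ are $L$-subobjects. The endomorphism of $M'=M_0^s/\ker\mu$ induced by $\theta_g$ kills $\mu(W^s)$ and has image $\mu(W'^s)$. Thus
\[
\dim\mu(W^s)+\dim\mu(W'^s)\le\dim M'=\tfrac52(\dim W+\dim W').
\]
So equality holds in \eqref{eq:stable} for $W$. Hence $W=0$, as required.

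\smallskip
STEP III: If $\Alg$ is rank-stable, then admissible endomorphisms have images of every dimension in $[0,\dim M_0]$. The ideal $J^2$ is generated on the left by the products $c_ic_j$. By Lemma~\ref{lem:objects}, $M$ is given by $\Alg$-modules $X_k$ with $J^2X_k=0$. The $R$-modules $JX_k=\sum_jc_jX_k$ and $\bar X_k=X_k/JX_k$ represent $M'$ and $M_0$. The morphism $\mu$ is represented by the maps $\mu_k\colon\bar X_k^s\to JX_k$, $(v_j)\mapsto\sum_jc_jv_j$. Put
\[
Q_{k,i}=\mu_k(z^i\ker\mu_k).
\]
For each fixed $i$ the object $(Q_{k,i})_k$ is zero, because $\ker\mu$ is invariant under $z$.

Each $Q_{k,i}$ is an $R$-submodule. Indeed, for $g\in R$ write $gc_j=\sum_lc_lg_{lj}$ in the $R$-bimodule $J/J^2$. Then $g\mu_k(v)=\mu_k((g_{lj})v)$. So the matrix $(g_{lj})\in\Mat_s(R)$ preserves $\ker\mu_k$, and it commutes with $z^i$.

Apply the Cayley--Hamilton theorem to right multiplication by $z$ on the left $R$-module $J/J^2$. It gives $g_0,\dots,g_{s-1}\in R$ such that $cz^s=\sum_{i<s}g_icz^i$ for all $c\in J/J^2$. By induction on $i$,
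\[
Q_{k,i}\subseteq Q_{k,0}+\dots+Q_{k,s-1}\quad\text{for all }i\text{ and }k.
\]
It follows that for any polynomials $p_k$, whatever their degrees, the endomorphism $\theta=(p_k(z))$ of $(\bar X_k)$ preserves $\ker\mu$. It commutes with $R$, and hence with $K$, so it is admissible. Step~III now follows from Lemma~\ref{lem:objects}(3), since $z$ is diffuse on $M_0$.

\smallskip
The conclusions of Steps II and III are incompatible, so $\Alg$ is not rank-stable.
\end{proof}

\subsection{Hyperbolic $3$-manifolds}
In the last application, a fibration over the circle takes the place of Lemma~\ref{lem:fg}.

\begin{theorem}\label{thm:3mfd}
The fundamental group $G$ of a finite-volume hyperbolic $3$-manifold is not rank-stable over $\C$.
\end{theorem}

\begin{proof}
By Agol \cite{Agol} and Wise \cite{Wise}, the manifold has a finite cover that fibers over the circle, and it has finite covers with arbitrarily large first Betti number. Passing to a common regular cover, we get a normal subgroup $H$ of finite index in $G$ and a surjection $(\phi,\phi_1,\phi_2,\phi_3)\colon H\to\Z^4$ such that $\Gamma=\ker\phi$ is finitely generated. The kernel $\mathfrak n$ of $\C[H]\to\C[H/\Gamma]$ is then finitely generated on each side.

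Take $E,a,b$ from Lemma~\ref{lem:rigid} with $L=\C(z)$. Let $h\in H$ act on $M=E\oplus E$ by
\[
z^{\phi(h)}\begin{pmatrix}1&\phi_1(h)+\phi_2(h)a+\phi_3(h)b\\0&1\end{pmatrix}.
\]
Then $\mathfrak nM=E\oplus0$ and $\mathfrak n^2M=0$. The induced $G$-object, restricted to $H$, is the sum $\widetilde M=\bigoplus_{g\in G/H}M^g$ of the conjugates of $M$. Suppose that $G$ is rank-stable. By Lemma~\ref{lem:objects}(1), $\widetilde M$ is given by $\C[H]$-modules $X_k$.

The annihilator $I$ of $\widetilde M$ contains the product $\mathfrak m$ of the ideals $(\mathfrak n^g)^2$, taken in any order. A product of ideals that are finitely generated on the left is again finitely generated on the left. Hence $\C[H]/\mathfrak m$ has a finite filtration by finitely generated modules over the Laurent polynomial rings $\C[H]/\mathfrak n^g$, and is a Noetherian left module. So $I$ is finitely generated on the left, and we may assume that $IX_k=0$. In particular, $H$ acts on $X_k$ by commuting operators.

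If $\Gamma^g\ne\Gamma$, then $\gamma-1$ is invertible on $M^g$ for some $\gamma\in\Gamma$. Thus $\widetilde M/\mathfrak n\widetilde M=(X_k/\mathfrak nX_k)$ is a sum of copies of $E$, indexed by the $g$ with $\Gamma^g=\Gamma$. Fix $h\in H$ with $\phi(h)=1$. It acts on each copy as $z^{\pm1}$, so it is diffuse on this quotient. By Lemma~\ref{lem:objects}(3), some $H$-endomorphism $(p_k(h))$ of $\widetilde M$ induces on the quotient a map with image of dimension $\frac12\dim E$. One of its components $\theta\colon M^g\to M^{g'}$ therefore induces a map $E\to E$ that is neither zero nor invertible.

The kernel $W$ and the image $W'$ of the latter map are $\C(z)$-subobjects. The restriction of $\theta$ to $\mathfrak nM^g\cong E$ kills $W+aW+bW$ and has image $W'+aW'+bW'$. Hence
\[
\dim(W+aW+bW)\le\dim E-\dim W'=\dim W.
\]
So $W$ is a non-zero proper subobject invariant under $a$ and $b$, contrary to Lemma~\ref{lem:rigid}(1).
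\end{proof}

\end{document}
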